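\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cory}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\hmu}{\widehat\mu}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Invariant subspaces for arbitrary weights]{Invariant subspaces for arbitrary weights: bilateral shifts and radial Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47A15; Secondary 47B37, 30H20, 43A15}
\keywords{Weighted shift, hyperinvariant subspace, radial weight, cyclic function}

\begin{abstract}
Let $T$ be a nonzero bilateral weighted shift on $\ell^p(\Z)$, $1\le p<\infty$. We prove that $T$ has a nontrivial hyperinvariant subspace. This solves the translation invariant subspace problem recorded by Shields in 1974. We also show that every Bergman space with a radial weight contains a non-cyclic function without zeros, which answers a question of Nikolski for all radial weights.
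\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weighted spaces}
Let $1\le p<\infty$. Given $\omega:\Z\to(0,\infty)$, the space $\ell^p(\omega)$ consists of the complex sequences $x$ with $x\omega\in\ell^p(\Z)$. Define the shift by $(Sx)(n)=x(n-1)$. Up to an isometry, $S$ on $\ell^p(\omega)$ is the \emph{bilateral weighted shift} $e_n\mapsto w_ne_{n+1}$ on $\ell^p(\Z)$ with $w_n=\omega(n+1)/\omega(n)$.

A closed subspace is \emph{translation invariant} if both $S$ and $S^{-1}$ preserve it. It is \emph{hyperinvariant} for an operator $T$ if every bounded operator commuting with $T$ preserves it. It is \emph{nontrivial} if it is neither $\{0\}$ nor the whole space.

By a \emph{radial measure} we mean a finite, positive, rotation invariant measure $\mu$ on the unit disk $\D$ such that
\[
\hmu(r):=\mu\{|z|>r\}>0,\quad 0\le r<1.
\]
The Bergman space $A^p_\mu$ consists of the holomorphic functions in $L^p(\mu)$. A function $f\in A^p_\mu$ is \emph{cyclic} if its polynomial multiples are dense.

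\subsection{Motivations}
The classical source of translation invariant subspaces is the following result.

\begin{theorem}[cf.\ Wermer \cite{We}]\label{t_We}
Let $S$ be bounded and invertible on $\ell^p(\omega)$. If
\[
\sum_{n\in\Z}\frac{\log^+\|S^n\|}{1+n^2}<\infty,
\]
then $\ell^p(\omega)$ has a nontrivial translation invariant subspace.
\end{theorem}

The question is whether the growth condition can be dropped.

\smallskip
\noindent\textbf{Problem A} (see Shields \cite{Sh}). Does every invertible bilateral weighted shift have a nontrivial subspace invariant under the shift and its inverse?
\smallskip

Positive answers are known under a variety of extra hypotheses. Apostol \cite{Ap} and Esterle \cite{Es01} studied Hilbert space shifts whose spectrum is a genuine annulus. Domar \cite{Do} used entire functions of exponential type to treat weights with a regular odd logarithm. Even weights were handled by Atzmon \cite{At00}; see also \cite{AG}. Several classes of strongly asymmetric weights were considered by Esterle \cite{Es97}, by Esterle and Volberg \cite{EV}, and by Borichev, Hedenmalm and Volberg \cite{BHV}. We know of no result that covers general weights, for which $\log\omega$ may oscillate irregularly between large positive and large negative values.

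The papers \cite{EV} and \cite{BHV} connect Problem~A with a question about holomorphic functions.

\smallskip
\noindent\textbf{Problem B} (see Nikolski \cite{Ni}). Does every space $A^p_\mu$ contain a non-cyclic function without zeros?
\smallskip

If $\hmu$ decreases slowly, then a singular inner function is an example. For rapidly decreasing regular weights, singular inner functions are cyclic \cite{Be,Ke,Ni}. Invariant subspaces without common zeros were found by Atzmon \cite{At97} and Borichev \cite{Bo}. Non-cyclic functions $f$ such that $1/f$ also lies in the space were constructed by Borichev and Hedenmalm \cite{BH} for the unweighted Bergman spaces, and in \cite{BHV} for a wide class of rapidly decreasing weights.

Our approach to Problem~B starts from an idea of Abakumov and Doubtsov \cite{AD}. They handle a weight of unrestricted growth in two steps. First, the graph of its logarithm is replaced by straight lines, that is, the weight is replaced by monomials. Second, the monomials are assembled into gap series in which a single term dominates on each annulus. The result is a pair of holomorphic functions that realize the full growth allowed by the weight.

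\subsection{Main results}

\subsubsection{Bilateral shifts}
The answer to Problem~A is positive.

\begin{theorem}\label{t_shift}
Every nonzero bounded bilateral weighted shift on $\ell^p(\Z)$, $1\le p<\infty$, or on $c_0(\Z)$ has a nontrivial hyperinvariant subspace. In particular, $\ell^p(\omega)$ has a nontrivial translation invariant subspace whenever $S$ and $S^{-1}$ are bounded on it.
\end{theorem}

Only the circular symmetry of the shift matters. Taking $(R_tx)(n)=e^{int}x(n)$, we obtain Theorem~\ref{t_shift} from the next statement.

\begin{theorem}\label{t_main}
Let $X$ be a complex Banach space, and let $(R_t)_{t\in\mathbb R}$ be a strongly continuous $2\pi$-periodic group of operators on $X$. Assume that the spaces
\[
X_n=\{x\in X:\ R_tx=e^{int}x\ \text{for all }t\},\quad n\in\Z,
\]
are finite dimensional. If $T\ne0$ is a bounded operator and $R_tT=e^{it}TR_t$ for all $t$, then $T$ has a nontrivial hyperinvariant subspace.
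\end{theorem}

In the proof, we cut the graph of $\log\omega$ by two horizontal lines. For the truncated weight, every arc of the unit circle gives an invariant subspace. We choose an arc whose subspace lies at a prescribed distance from a fixed vector, and then remove the truncation. This limiting procedure goes back to Aronszajn and Smith \cite{AS}, and it needs a compact operator. The main observation is that division of $x(n)$ by $n$ is compact for every weight and preserves the subspaces of all arcs, up to a term of finite rank. The latter fact is the familiar division property of Paley--Wiener spaces (cf.\ \cite{dB}).

\subsubsection{Bergman spaces}
The answer to Problem~B is also positive.

\begin{theorem}\label{t_berg}
Let $\mu$ be a radial measure and let $1\le p<\infty$. Then $A^p_\mu$ contains a non-cyclic function $f$ without zeros in $\D$. If
\begin{equation}\label{e_large}
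\limsup_{r\to1}\,(1-r)^\gamma\log\frac1{\hmu(r)}=\infty\quad\text{for some }\gamma>0,
\end{equation}
then $f$ can be chosen so that also $1/f\in A^p_\mu$.
\end{theorem}

This proof uses both steps of \cite{AD}, applied to the weight $\log(1/\hmu)$. We fit monomials $a_Nr^N$ under this weight and multiply the functions $\exp(a_Nz^N)$ along a sparse sequence of $N$. The product is so large that $|f|^p\mu$ dominates a multiple of a measure representing the origin. The principle that extremal growth prevents cyclicity is due to \cite{BH,BHV}. The gradual construction of the representing measure is in the spirit of Brown's method \cite{Br}.

\begin{rem}
Condition \eqref{e_large} concerns only a sequence of radii, and no regularity of $\mu$ is assumed. We do not decide whether $1/f\in A^p_\mu$ can always be achieved when \eqref{e_large} fails.
\end{rem}

\subsection{Applications}
Theorem~\ref{t_main} covers shifts with matrix weights and shifts of unconditional bases. It also solves the translation invariant subspace problem for weighted $L^p$ spaces on $\mathbb R$ and on all other locally compact abelian groups.

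\subsection{Organization of the paper}
Theorem~\ref{t_main} is proved in Section~\ref{s_seq}, and Theorem~\ref{t_berg} in Section~\ref{s_berg}. These two sections are independent. Section~\ref{s_appl} contains the applications.

\section{$X$ is a space of sequences}\label{s_seq}

Throughout this section, $X$, $R_t$ and $T$ are as in Theorem~\ref{t_main}.

\subsection{Reduction to the shift}
After renorming $X$, we may assume that the operators $R_t$ are isometries. For $\kappa\in L^1(0,2\pi)$, put
\[
R[\kappa]x=\frac1{2\pi}\int_0^{2\pi}\kappa(t)R_tx\,dt,\qquad
\|\kappa\|_1=\frac1{2\pi}\int_0^{2\pi}|\kappa(t)|\,dt.
\]
Then $P_n=R[e^{-int}]$ is a projection onto $X_n$. By Fej\'er's theorem, the spaces $X_n$ span a dense subspace, and $x$ is determined by the vectors $P_nx$.

The kernel of $T$ and the closure of its range are hyperinvariant, and $T\neq 0$. Hence we may assume that $T$ is injective and has dense range. Since $P_{n+1}T=TP_n$ and $\dim X_n<\infty$, the operator $T$ then maps $X_n$ bijectively onto $X_{n+1}$.

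Identify $X_0$ with $\C^d$, $d\ge1$, and identify $x\in X$ with the sequence
\[
x(n)=T^{-n}P_nx\in\C^d,\quad n\in\Z,
\]
where the powers of $T$ refer to these bijections. In this model $T=S$, the coordinates $x(n)$ are continuous, and the space $c_{00}$ of finitely supported sequences is dense in $X$. A vector $v\in\C^d$ is viewed as a sequence supported at $0$. We have
\begin{equation}\label{e_mult}
(R[\kappa]x)(n)=\Big(\frac1{2\pi}\int_0^{2\pi}\kappa(t)e^{int}\,dt\Big)\,x(n),
\end{equation}
and we use this formula to define $R[\kappa]$ on arbitrary sequences.

Call an operator $A$ \emph{monomial} if $(Ax)(n)=Bx(n-j)$ for some $j\in\Z$ and some $d\times d$ matrix $B$. The next lemma is standard (cf.\ \cite{Sh}).

\begin{lemma}\label{l_comm}
If a closed subspace of $X$ is invariant under all monomial operators that are bounded on $X$, then it is hyperinvariant for $S$.
\end{lemma}
\begin{proof}
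Let $A$ commute with $S$. Then so does $R_tAR_{-t}$, and hence so does
\[
A_j=\frac1{2\pi}\int_0^{2\pi}e^{-ijt}R_tAR_{-t}\,dt .
\]
The bounded operator $A_j$ maps $X_n$ into $X_{n+j}$. Since it commutes with $S$, the matrix of this map does not depend on $n$, so $A_j$ is monomial. By Fej\'er's theorem, the Ces\`aro means of $\sum_jA_j$ converge strongly to $A$.
\end{proof}

\subsection{Truncated norms}
Write $\ell^2=\ell^2(\Z,\C^d)$. For $N=1,2,\dots$ and $x\in\ell^2$, put
\[
\|x\|_{(N)}=\max\Big\{\,\frac{\|x\|_2}{N},\ \inf_{u\in c_{00}}\big(\|u\|_X+N\|x-u\|_2\big)\Big\}.
\]
If $X=\ell^2(\omega)$, then, up to an absolute factor, this is the norm of $\ell^2(\omega_N)$, where $\log\omega_N$ is $\log\omega$ truncated at the levels $\pm\log N$.

\begin{lemma}\label{l_norm}
The norm $\|\cdot\|_{(N)}$ is equivalent to $\|\cdot\|_2$. Moreover:
\begin{itemize}
\item[(i)] $\|u\|_{(N)}\le\max\{\|u\|_X,\|u\|_2/N\}$ for $u\in c_{00}$;
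\item[(ii)] $|x(n)|\le C_n\|x\|_{(N)}$, where $C_n$ does not depend on $N$;
\item[(iii)] $\|R[\kappa]x\|_{(N)}\le\|\kappa\|_1\|x\|_{(N)}$ for $\kappa\in L^1(0,2\pi)$;
\item[(iv)] if a monomial operator $A$ is bounded on $X$, then $\|Ax\|_{(N)}\le C_A\|x\|_{(N)}$, where $C_A$ does not depend on $N$;
\item[(v)] if $\kappa$ is a trigonometric polynomial and $N\ge N(\kappa)$, then
\[
\|R[\kappa]x\|_X\le\|\kappa\|_1\|x\|_{(N)},\quad x\in\ell^2.
\]
\end{itemize}
\end{lemma}
\begin{proof}
The choice $u=0$ gives $\|x\|_{(N)}\le N\|x\|_2$, and the choice $u=x$ gives (i). Property (ii) holds because $x\mapsto x(n)$ is bounded on both $X$ and $\ell^2$. The operators $R_t$ and $A$ preserve $c_{00}$. The former are isometric and the latter is bounded, on both $X$ and $\ell^2$. This gives (iii) and (iv).

In (v), the operator $R[\kappa]$ maps $\ell^2$ boundedly into a finite dimensional subspace of $c_{00}$. Hence
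\[
\|R[\kappa]x\|_X\le\|\kappa\|_1\|u\|_X+C_\kappa\|x-u\|_2,\quad u\in c_{00}.
\]
For $\kappa\ne0$, it suffices to take $N\ge C_\kappa/\|\kappa\|_1$.
\end{proof}

Let $\dist_N$ denote the distance in the norm $\|\cdot\|_{(N)}$.

\subsection{Subspaces associated with arcs}
For $x\in\ell^2$, put $\widehat x(\theta)=\sum_nx(n)e^{in\theta}$. For $0\le a\le2\pi$, consider the closed subspace
\[
V_a=\{x\in\ell^2:\ \widehat x=0\ \text{a.e.\ on }(a,2\pi)\}.
\]
We have $V_0=\{0\}$ and $V_{2\pi}=\ell^2$. Each $V_a$ is invariant under all monomial operators.

Put $k(t)=i(t-\pi)$, $0<t<2\pi$. By \eqref{e_mult},
\[
(R[k]x)(n)=\frac{x(n)}n\quad(n\ne0),\qquad (R[k]x)(0)=0.
\]

\begin{lemma}\label{l_arc}
{\rm(i)} For fixed $N$ and $v\in\ell^2$, the function $a\mapsto\dist_N(v,V_a)$ is continuous.

{\rm(ii)} If $F\in V_a$ and $F(0)=0$, then $R[k]F+c\in V_a$ for some $c\in\C^d$.
\end{lemma}
\begin{proof}
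(i) The function is non-increasing. It is left continuous because $\bigcup_{b<a}V_b$ is dense in $V_a$. Now let $b$ decrease to $a$. By reflexivity, $V_b$ contains a point nearest to $v$, and these points have a weak cluster point in $\bigcap_{b>a}V_b=V_a$. Since the norm is weakly lower semicontinuous, right continuity follows.

(ii) Put $H(\theta)=i\int_0^\theta\widehat F(s)\,ds$. The condition $F(0)=0$ gives $H(2\pi)=H(0)=0$. Also, $H$ is constant on $[a,2\pi]$, so it vanishes there. Integration by parts shows that the Fourier coefficients of $H$ are $F(n)/n$ for $n\ne0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t_main}}
Let $v_1,\dots,v_d$ be the standard basis of $\C^d$. Fix a small $\ep>0$. Its size, and the constants implied in $O(\ep)$ below, depend only on $d$ and on the constants $C_{-1},C_0,C_1$ of Lemma~\ref{l_norm}(ii).

\smallskip
\emph{Step 1: choice of the arcs.}
The continuous function $a\mapsto\max_j\dist_N(v_j,V_a)$ is at least $1/C_0$ at $a=0$ and vanishes at $a=2\pi$. So, for each $N$, there is a subspace $W_N=V_{a_N}$ such that
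\begin{equation}\label{e_dist}
\max_{1\le j\le d}\dist_N(v_j,W_N)=\ep.
\end{equation}

\emph{Step 2: the limit subspace.}
Fix a free ultrafilter on $\mathbb N$. In the rest of the proof, all limits in $N$ are taken along it. Put
\[
\delta(u)=\lim_N\dist_N(u,W_N),\quad u\in c_{00}.
\]
By Lemma~\ref{l_norm}(i), $\delta$ is a seminorm and $\delta(u)\le\|u\|_X$. Thus $\delta$ extends continuously to $X$, and
\[
M=\{x\in X:\ \delta(x)=0\}
\]
is a closed subspace.

If a monomial operator $A$ is bounded on $X$, then $AW_N\subset W_N$, and Lemma~\ref{l_norm}(iv) gives $\delta(Ax)\le C_A\delta(x)$. So $M$ is hyperinvariant by Lemma~\ref{l_comm}. By \eqref{e_dist}, $\max_j\delta(v_j)=\ep$, hence $M\ne X$. It remains to find a nonzero vector in $M$.

\smallskip
\emph{Step 3: elements of $W_N$ that vanish at $0$.}
Choose $x_{N,j}\in W_N$ with $\|x_{N,j}-v_j\|_{(N)}\le\ep$. By Lemma~\ref{l_norm}(ii),
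\[
x_{N,j}(0)=v_j+O(\ep),\qquad x_{N,j}(\pm1)=O(\ep).
\]
For small $\ep$, we can therefore write $x_{N,1}(-1)=\sum_jb_{N,j}\,x_{N,j}(0)$ with $b_{N,j}=O(\ep)$. Put
\[
F_N=Sx_{N,1}-\sum_{j=1}^db_{N,j}\,x_{N,j}\in W_N.
\]
Then $F_N(1)=v_1+O(\ep)$. Using Lemma~\ref{l_norm}(i) and (iv), we obtain
\begin{equation}\label{e_FN}
F_N(0)=0,\qquad|F_N(1)|\ge\tfrac12,\qquad\|F_N\|_{(N)}\le C,
\end{equation}
where $C$ does not depend on $N$.

By Lemma~\ref{l_arc}(ii), there are $c_N\in\C^d$ such that
\begin{equation}\label{e_GN}
R[k]F_N+c_N\in W_N.
\end{equation}
Put $\tau_N=(1+|c_N|)^{-1}$ and
\[
\tau=\lim_N\tau_N,\qquad c=\lim_N\tau_Nc_N,\qquad F(n)=\lim_NF_N(n).
\]
The last limit is finite by Lemma~\ref{l_norm}(ii). We have $\tau+|c|=1$ and $F(1)\ne0$.

\smallskip
\emph{Step 4: passage to the limit.}
Let $\kappa$ be a trigonometric polynomial. The sequences $R[\kappa]F_N$ lie in a fixed finite dimensional subspace of $c_{00}$ and converge there to $R[\kappa]F$. By Lemma~\ref{l_norm}(v) and \eqref{e_FN},
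\begin{equation}\label{e_cauchy}
\|R[\kappa]F\|_X\le C\|\kappa\|_1.
\end{equation}
Put $u_\kappa=\tau R[\kappa]F+c\in c_{00}$. By Lemma~\ref{l_norm}(i),
\[
\lim_N\big\|u_\kappa-\tau_N(R[\kappa]F_N+c_N)\big\|_{(N)}=0.
\]
Combining this with \eqref{e_GN} and Lemma~\ref{l_norm}(iii), we get
\begin{equation}\label{e_small}
\delta(u_\kappa)\le\lim_N\tau_N\|R[\kappa-k]F_N\|_{(N)}\le C\|\kappa-k\|_1.
\end{equation}

Now let $\kappa$ tend to $k$ in $L^1$. By \eqref{e_cauchy}, the vectors $u_\kappa$ converge in $X$ to a vector $G$. By \eqref{e_small}, $G\in M$. Finally, $G(0)=c$ and $G(1)=\tau F(1)$. Since $\tau+|c|=1$ and $F(1)\neq0$, we have $G\ne0$. Thus $M$ is nontrivial, which proves Theorem~\ref{t_main}. \qed

\section{$X$ is a Bergman space}\label{s_berg}

In this section, $\|\cdot\|$ is the norm of $A^p_\mu$, and $m$ is normalized Lebesgue measure on the unit circle $\T$. Integral means of a holomorphic function increase with the radius. Together with the Poisson estimate, this gives
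\begin{equation}\label{e_point}
|g(z)|^p\le\frac{4\|g\|^p}{(1-|z|)\,\hmu\big(\frac{1+|z|}2\big)},\quad g\in A^p_\mu,\ z\in\D.
\end{equation}
In particular, $A^p_\mu$ is complete and point evaluations are continuous.

\subsection{Slowly decreasing weights}
The following lemma is a special case of classical results \cite{Be,Ke,Ni}. We include its short proof.

\begin{lemma}\label{l_slow}
If $\log(1/\hmu(r))\le C(1-r)^{-1/2}$, then $\Theta(z)=\exp\big(-\frac{1+z}{1-z}\big)$ is not cyclic in $A^p_\mu$.
\end{lemma}
\begin{proof}
Use the variable $s=(1+z)/(1-z)$, so that $\Theta=e^{-s}$ and $1-|z|^2=4\re s/|s+1|^2$. Let
\[
\Omega=\{s:\ \re s>1+|\im s|^{1/2}\}.
\]
On $\partial\Omega$, the quantity $\re s$ is comparable to $|s|^{1/2}$, and $1-|z|$ is comparable to $|s|^{-3/2}$. Also, $\re s^{3/4}\ge\cos(3\pi/8)|s|^{3/4}$. Hence \eqref{e_point} provides a constant $C'$ such that every polynomial $P$ satisfies
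\[
|P(z)\exp(-C's^{3/4})|\le\|P\Theta\|,\quad s\in\partial\Omega.
\]
The left side tends to $0$ as $s\to\infty$ in $\Omega$, so the inequality holds throughout $\Omega$. If $P_j\Theta\to1$ in $A^p_\mu$, then we obtain $e^s\le\|1\|\exp(C's^{3/4})$ for all real $s>1$. This is false.
\end{proof}

Lemma~\ref{l_slow} proves Theorem~\ref{t_berg} when \eqref{e_large} fails. From now on, we assume \eqref{e_large} and put $\rho=2^{-\gamma/2}$.

\subsection{Tangent monomials}
For $s\ge0$, let
\[
J(s)=\int_\T|e^{s\xi}-1|^p\,dm(\xi).
\]
The function $(e^z-1)/z$ is entire, so $J(s)/s^p$ is non-decreasing. Therefore
\begin{equation}\label{e_J}
s^p\le J(s)\le e^{ps},\qquad J(bs)\ge bJ(s)\quad\text{for }b\ge1.
\end{equation}
Fix $K>0$. For $N=1,2,\dots$, let $a_N>0$ be the unique number such that
\[
K\int_\D J(a_N|z|^N)\,d\mu(z)=1.
\]
Put
\[
E_N(z)=\exp(a_Nz^N),\qquad\lambda_N=K|E_N-1|^p\mu.
\]
Then $\lambda_N$ is a probability measure, invariant under rotation by $2\pi/N$.

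This normalization is an integral substitute for the tangent lines of \cite{AD}. Informally, $pa_Nr^N$ touches $\log(1/\hmu(r))$ from below, and $\lambda_N$ sits near the contact. We need contacts at distance at least of order $1/N$ from $\T$.

\begin{lemma}\label{l_tangent}
For every $K>0$:
\begin{itemize}
\item[(i)] $E_N\to1$ locally uniformly in $\D$ as $N\to\infty$;
\item[(ii)] $\lambda_N\{|z|^N\le\rho\}\ge1-\rho$ for infinitely many $N$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{e_J}, $K\hmu(r)(a_Nr^N)^p\le1$ for each $r<1$. Hence $a_Nr^N\to0$ for each $r<1$, which is (i).

Suppose that (ii) fails. Then $\lambda_N\{|z|^N>\rho\}>\rho$ for all $N\ge N_0$. If $|z|^N>\rho$, then \eqref{e_J} gives
\[
J(\rho^{-2}a_N|z|^{2N})\ge J(\rho^{-1}a_N|z|^N)\ge\rho^{-1}J(a_N|z|^N).
\]
Integrating, we obtain $K\int J(\rho^{-2}a_N|z|^{2N})\,d\mu>1$. Thus $a_{2N}\le\rho^{-2}a_N=2^\gamma a_N$, and so $a_N\le CN^\gamma$ for $N=2^jN_0$. On the other hand,
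\[
\rho<\lambda_N\{|z|^N>\rho\}\le Ke^{pa_N}\,\hmu(\rho^{1/N}).
\]
Since $\hmu$ is monotone and $1-\rho^{1/N}$ is comparable to $1/N$, it follows that $\log(1/\hmu(r))=O((1-r)^{-\gamma})$. This contradicts \eqref{e_large}.
\end{proof}

\subsection{The induction step}
For a finite positive measure $\nu$ with compact support in $\D$, define its balayage by
\[
\mathcal B\nu(\xi)=\int\frac{1-|z|^2}{|\xi-z|^2}\,d\nu(z),\quad\xi\in\T.
\]
This is a smooth function, and $\int P\,d\nu=\int_\T P\,\mathcal B\nu\,dm$ for every polynomial $P$. Let $\mathcal E$ be the set of functions $e^h$, where $h$ is holomorphic in $\D$ and $C^\infty$ in $\overline\D$.

\begin{lemma}\label{l_step}
There is $c=c(\rho,p)\in(0,1)$ with the following property. Let $f\in\mathcal E$, let $L$ be a strictly positive smooth function on $\T$, and let $r,\ep\in(0,1)$. Then there are $g\in\mathcal E$ and a positive measure $\nu$ with compact support in $\{r<|z|<1\}$ such that
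\begin{itemize}
\item[(i)] $|g/f-1|<\ep$ for $|z|\le r$;
\item[(ii)] $\|g-f\|\le2\big(\int_\T L\,dm\big)^{1/p}$ and $\|1/g-1/f\|<\ep$;
\item[(iii)] $\nu\le|g|^p\mu$;
\item[(iv)] $\mathcal B\nu<L$ on $\T$, and $\nu(\D)\ge c\int_\T L\,dm$.
\end{itemize}
\end{lemma}
\begin{proof}
Extend $L$ to a strictly positive continuous function on $\overline\D$, and write $\Lambda=\int_\T L\,dm$.

\smallskip
\emph{Step 1: levelling the modulus.}
Fix a closed arc $I\subset\T$ with $m(I)=1/4$. Fix a smooth function $\phi:\T\to[-1/2,1]$ with mean zero such that $\phi=1$ on $I$. Choose $K$ so large that, on $\T$,
\begin{equation}\label{e_K}
KL>|f|^p,\qquad K^{-1/2}L^{1/2}|f|^{-3p/2}<(\ep/2)^p.
\end{equation}
Let $Q_n\in\mathcal E$ be the outer function with $Q_n(0)>0$ and
\[
\log|Q_n(\xi)|^p=\phi(\xi^n)\log\frac{KL(\xi)}{|f(\xi)|^p},\quad\xi\in\T.
\]
The right side is bounded uniformly in $n$ and tends weakly to $0$. Hence $Q_n$ and $1/Q_n$ are uniformly bounded and tend to $1$ locally uniformly in $\D$. By dominated convergence, $fQ_n\to f$ and $1/(fQ_n)\to1/f$ in $A^p_\mu$. For the set $I_n=\{\xi\in\T:\xi^n\in I\}$, we have $\int_{I_n}L\,dm\to\Lambda/4$.

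Fix $n$ so large that $f_*=fQ_n$ satisfies $|f_*/f-1|<\ep/2$ for $|z|\le r$, and
\[
\|f_*-f\|<\tfrac12\Lambda^{1/p},\qquad\|1/f_*-1/f\|<\ep/2,\qquad\int_{I_n}L\,dm>\Lambda/5.
\]
Since $-1/2\le\phi\le1$, the inequalities \eqref{e_K} give
\begin{equation}\label{e_level}
|f_*|^p\le KL,\qquad K^{-1}|f_*|^{-p}<(\ep/2)^p\quad\text{on }\T.
\end{equation}
Moreover, $|f_*|^p=KL$ on $I_n$. Choose a continuous function $\chi:\overline\D\to[0,1]$ that equals $1$ on $I_n$ and is supported in the relatively open set
\[
\{z\in\overline\D:\ |z|>r,\ 2|f_*(z)|^p>KL(z)\}.
\]

\emph{Step 2: adding a monomial.}
Use the above $K$ in Lemma~\ref{l_tangent}, and let $N\to\infty$ through the values given by part (ii) of that lemma. Put $g=f_*E_N$. By Lemma~\ref{l_tangent}(i), property (i) holds for large $N$.

We use the following simple fact. Suppose that probability measures on $\D$ are invariant under rotation by $2\pi/N$, and that their masses on each compact subset of $\D$ tend to $0$. Then they converge weakly to $m$ on $\overline\D$. Indeed, any weak limit is a rotation invariant probability measure on $\T$.

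This fact applies to $\lambda_N$. It also applies to $K|1/E_N-1|^p\mu$, which is the rotation of $\lambda_N$ by $\pi/N$. By \eqref{e_level},
\begin{align*}
\|g-f_*\|^p&\to K^{-1}\int_\T|f_*|^p\,dm\le\Lambda,\\
\|1/g-1/f_*\|^p&\to K^{-1}\int_\T|f_*|^{-p}\,dm<(\ep/2)^p.
\end{align*}
So (ii) holds for large $N$.

\smallskip
\emph{Step 3: the measure $\nu$.}
Let $\sigma_N$ be the restriction of $\lambda_N$ to the set $\{|z|^N\le\rho,\ |E_N|\ge1\}$. By dominated convergence, $\lambda_N\{|E_N|<1\}\to0$. Hence, for large $N$,
\[
\frac{1-\rho}2\le\sigma_N(\D)\le1,\qquad\sigma_N\le2^pK|E_N|^p\mu.
\]
Put
\[
\nu=t\chi L\,\sigma_N,\qquad t=2^{-p-2}(1-\rho).
\]
This measure has compact support in $\{r<|z|<1\}$. By the choice of $\chi$, we have $\nu\le2^{p+1}t\,|g|^p\mu$, so (iii) holds.

The measures $\sigma_N/\sigma_N(\D)$ converge weakly to $m$, and $\int_\T\chi L\,dm>\Lambda/5$. Thus $\nu(\D)\ge c\Lambda$ for large $N$, where $c=t(1-\rho)/10$.

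It remains to estimate the balayage. Averaging the Poisson kernel over the rotations by multiples of $2\pi/N$, we obtain
\[
\mathcal B\sigma_N(\xi)=\int\frac{1-|z|^{2N}}{|\xi^N-z^N|^2}\,d\sigma_N(z)\le\frac2{1-\rho}.
\]
Choose $\eta>0$ such that $L(z)\le2L(\xi)$ whenever $\xi\in\T$ and $|z-\xi|<\eta$. Then
\[
\mathcal B\nu(\xi)\le\frac{4t}{1-\rho}L(\xi)+\frac{t\max L}{\eta^2}\int(1-|z|^2)\,d\lambda_N(z).
\]
The first term equals $2^{-p}L(\xi)$. The second does not depend on $\xi$ and tends to $0$. So (iv) holds for large $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{t_berg}}
Fix $\beta>0$ such that $4\beta\|1\|<1$. Start with $f_0\equiv\beta$ and $L_0\equiv1$.

Suppose that $f_{j-1}$, $L_{j-1}$ and $\nu_1,\dots,\nu_{j-1}$ have been constructed. Choose $r_j\in(0,1)$ such that the disk $\{|z|\le r_j\}$ contains the supports of these measures. Apply Lemma~\ref{l_step} to $f_{j-1}$, $L_{j-1}$, $r_j$ and $\ep=4^{-j}$. Denote the resulting pair by $f_j$, $\nu_j$, and put
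\[
L_j=L_{j-1}-\mathcal B\nu_j.
\]
By property (iv), $L_j$ is strictly positive and $\int_\T L_j\,dm\le(1-c)^j$. So the induction continues.

By property (ii), both $(f_j)$ and $(1/f_j)$ converge in $A^p_\mu$. Hence $f=\lim f_j$ has no zeros, and $f,1/f\in A^p_\mu$. By property (i), $|f(0)|\le2\beta$, and $|f|\ge|f_j|/2$ on the support of $\nu_j$. These supports are pairwise disjoint, so property (iii) gives
\begin{equation}\label{e_reverse}
\nu:=\sum_{j\ge1}\nu_j\le2^p|f|^p\mu.
\end{equation}

For every polynomial $P$,
\[
P(0)=\int_\T P\,dm=\sum_{i=1}^j\int P\,d\nu_i+\int_\T PL_j\,dm,
\]
and the last integral tends to $0$ as $j\to\infty$. Therefore $\nu$ is a probability measure, and $P(0)=\int P\,d\nu$. By H\"older's inequality and \eqref{e_reverse},
\[
|P(0)|\le\Big(\int|P|^p\,d\nu\Big)^{1/p}\le2\|Pf\|.
\]
If $f$ were cyclic, we could choose polynomials $P_j$ with $P_jf\to1$ in $A^p_\mu$. This would give
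\[
\frac1{2\beta}\le\frac1{|f(0)|}\le2\|1\|,
\]
contrary to the choice of $\beta$. Hence $f$ is not cyclic. \qed

\section{Applications}\label{s_appl}

\subsection{Matrix weights and unconditional bases}
In each case of the next corollary, multiplication of the $n$th coordinate by $e^{int}$ defines a group that satisfies the hypotheses of Theorem~\ref{t_main}.

\begin{cory}
Let $T$ be a nonzero bounded operator of one of the following types:
\begin{itemize}
\item[(i)] $(Tx)(n)=B_nx(n-1)$ on $\ell^p(\Z,\C^d)$, $1\le p<\infty$, where the $B_n$ are $d\times d$ matrices;
\item[(ii)] $Te_n=w_ne_{n+1}$, where $(e_n)_{n\in\Z}$ is an unconditional basis of a complex Banach space.
\end{itemize}
Then $T$ has a nontrivial hyperinvariant subspace.
\end{cory}

\subsection{Weighted spaces on groups}
Let $G\ne\{0\}$ be a locally compact abelian group. Let $\omega:G\to(0,\infty)$ be a continuous function such that
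\begin{equation}\label{e_group}
s\mapsto\sup_{t\in G}\frac{\omega(t+s)}{\omega(t)}\quad\text{is bounded on compact sets.}
\end{equation}
The space $L^p(G,\omega)$ consists of the functions $f$ with $f\omega\in L^p(G)$.

\begin{cory}
For $1\le p<\infty$, the space $L^p(G,\omega)$ has a nontrivial closed subspace invariant under all translations.
\end{cory}
\begin{proof}
Take $\alpha\in G\setminus\{0\}$. The subgroup generated by $\alpha$ is either relatively compact or a discrete copy of $\Z$ \cite[Theorem~2.3.2]{Ru}. In the first case, the $\alpha$-periodic functions form the required subspace.

In the second case, put $\omega_0(n)=\omega(n\alpha)$, and let $q$ be the exponent conjugate to $p$. By Theorem~\ref{t_shift} and the Hahn--Banach theorem, there are nonzero $x\in\ell^p(\omega_0)$ and $y\in\ell^q(1/\omega_0)$ such that
\[
\sum_nx(n-j)\,y(n)=0,\quad j\in\Z.
\]
Choose a nonzero $\varphi\in C_c(G)$ whose translates by the multiples of $\alpha$ have disjoint supports. Put
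\[
f(t)=\sum_nx(n)\varphi(t-n\alpha),\qquad g(t)=\sum_ny(n)\varphi(t-n\alpha).
\]
By \eqref{e_group}, $f$ and $g$ are nonzero elements of $L^p(G,\omega)$ and $L^q(G,1/\omega)$, respectively. For every $s\in G$,
\[
\int_Gf(t-s)g(t)\,dt=\sum_j\Big(\int_G\varphi(t-s)\varphi(t-j\alpha)\,dt\Big)\sum_nx(n-j)\,y(n)=0.
\]
Here only finitely many $j$ contribute, and the inner sums converge absolutely. Hence the translates of $f$ span a nontrivial closed subspace.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD}
E.~Abakumov and E.~Doubtsov, \emph{Moduli of holomorphic functions and logarithmically convex radial weights}, Bull. Lond. Math. Soc. \textbf{47} (2015), 519--532; arXiv:1301.6216.

\bibitem{Ap}
C.~Apostol, \emph{Hyperinvariant subspaces for bilateral weighted shifts}, Integral Equations Operator Theory \textbf{7} (1984), 1--9.

\bibitem{AS}
N.~Aronszajn and K.~T. Smith, \emph{Invariant subspaces of completely continuous operators}, Ann. of Math. (2) \textbf{60} (1954), 345--350.

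\bibitem{At97}
A.~Atzmon, \emph{Entire functions, invariant subspaces and Fourier transforms}, Israel Math. Conf. Proc. \textbf{11} (1997), 37--52.

\bibitem{At00}
A.~Atzmon, \emph{The existence of translation invariant subspaces of symmetric self-adjoint sequence spaces on $\Z$}, J. Funct. Anal. \textbf{178} (2000), 372--380.

\bibitem{AG}
A.~Atzmon and G.~Godefroy, \emph{An application of the smooth variational principle to the existence of nontrivial invariant subspaces}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{332} (2001), 151--156.

\bibitem{Be}
A.~Beurling, \emph{A critical topology in harmonic analysis on semigroups}, Acta Math. \textbf{112} (1964), 215--228.

\bibitem{Bo}
A.~Borichev, \emph{Invariant subspaces of given index in Banach spaces of analytic functions}, J. Reine Angew. Math. \textbf{505} (1998), 23--44.

\bibitem{BH}
A.~Borichev and H.~Hedenmalm, \emph{Harmonic functions of maximal growth: invertibility and cyclicity in Bergman spaces}, J. Amer. Math. Soc. \textbf{10} (1997), 761--796.

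\bibitem{BHV}
A.~Borichev, H.~Hedenmalm, and A.~Volberg, \emph{Large Bergman spaces: invertibility, cyclicity, and subspaces of arbitrary index}, J. Funct. Anal. \textbf{207} (2004), 111--160.

\bibitem{dB}
L.~de~Branges, \emph{Hilbert spaces of entire functions}, Prentice-Hall, Englewood Cliffs, NJ, 1968.

\bibitem{Br}
S.~W. Brown, \emph{Some invariant subspaces for subnormal operators}, Integral Equations Operator Theory \textbf{1} (1978), 310--333.

\bibitem{Do}
Y.~Domar, \emph{Entire functions of order $\le1$, with bounds on both axes}, Ann. Acad. Sci. Fenn. Math. \textbf{22} (1997), 339--348.

\bibitem{Es97}
J.~Esterle, \emph{Singular inner functions and biinvariant subspaces for dissymmetric weighted shifts}, J. Funct. Anal. \textbf{144} (1997), 64--104.

\bibitem{Es01}
J.~Esterle, \emph{Apostol's bilateral weighted shifts are hyper-reflexive}, Oper. Theory Adv. Appl., vol.~127, Birkh\"auser, Basel, 2001, pp.~243--266.

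\bibitem{EV}
J.~Esterle and A.~Volberg, \emph{Asymptotically holomorphic functions and translation invariant subspaces of weighted Hilbert spaces of sequences}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 185--230.

\bibitem{Ke}
M.~V. Keldysh, \emph{Sur l'approximation en moyenne par polyn\^omes des fonctions d'une variable complexe}, Mat. Sb. \textbf{16} (1945), 1--20.

\bibitem{Ni}
N.~K. Nikolski, \emph{Selected problems of weighted approximation and spectral analysis}, Trudy Mat. Inst. Steklov. \textbf{120} (1974); English transl., Amer. Math. Soc., Providence, RI, 1976.

\bibitem{Ru}
W.~Rudin, \emph{Fourier analysis on groups}, Interscience, New York, 1962.

\bibitem{Sh}
A.~L. Shields, \emph{Weighted shift operators and analytic function theory}, Topics in operator theory, Math. Surveys, vol.~13, Amer. Math. Soc., Providence, RI, 1974, pp.~49--128.

\bibitem{We}
J.~Wermer, \emph{The existence of invariant subspaces}, Duke Math. J. \textbf{19} (1952), 615--622.

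\end{thebibliography}

\end{document}
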